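# Annihilation operators and fixed points of affine Schubert varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

This note computes the scheme of torus fixed points on any Schubert variety in the affine Grassmannian of a simply laced group. The answer was predicted by X. Zhu [Z]: functions on the fixed scheme are dual to a level one Demazure module. We prove this in all simply laced types, $E_7$ and $E_8$ included, and over $\mathbb Z$. The tool comes from Beilinson's paper [B]; no knowledge of chiral algebras is needed.

The idea is as follows. In [B] a module over the Heisenberg algebra is treated as a sheaf on the spectrum of the algebra $\operatorname{Sym}\mathfrak t[[t]]$ of annihilation operators. Points of this spectrum are polar parts of connections on the punctured disc. The lattice vertex algebra lives on the gauge orbit of the trivial connection, and $g\mapsto d\log g$ identifies this orbit with the affine Grassmannian of the torus. A Demazure module is not stable under the creation operators, but it is stable under the annihilation operators. So it is a coherent sheaf on the same orbit. The Grassmannian of the torus is also the fixed locus in the Grassmannian of the group, and the support of our sheaf turns out to be the fixed scheme of the Schubert variety.

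Here is the statement. Let $G$ be a simply laced simple group, $T$ a maximal torus, and $\mathcal L$ the level one line bundle on the affine Grassmannian. For a Schubert variety $X$ denote by $X^T$ its scheme of fixed points. This is a finite scheme, usually not reduced.

**Conjecture** (Zhu). Over $\mathbb C$, if $X$ is the closure of a $G[[t]]$-orbit, then the restriction map $H^0(X,\mathcal L)\to H^0(X^T,\mathcal L)$ is an isomorphism.

**Theorem.** The restriction map is an isomorphism for the closure $X$ of any Iwahori orbit, over any commutative ring. In particular $X^T$ is finite and flat over $\mathbb Z$.

*Remarks.* (i) Zhu proved surjectivity in general, and injectivity in types $A$, $D$ and for some coweights in type $E$. Besson and Hong [BH] completed $E_6$. These proofs reduce to fundamental coweights and treat them case by case. As far as I know, the remaining cases of $E_7$ and $E_8$ were open, and so were the versions for Iwahori orbits and for positive characteristic. Our proof is uniform. It takes the Frenkel–Kac–Segal description of the basic representation as input, whereas Zhu deduced that description from his theorem.

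(ii) Hikita's conjecture [H] identifies functions on the fixed scheme of a slice in $X$ with the cohomology of a Nakajima quiver variety. For Dynkin quivers it was studied in [KTWWY] and [DK] by way of Zhu's theorem. We obtain it for all ADE quivers and all framings, with integral coefficients.

(iii) The proof shows that suitable linear sections of the Grassmannian are determined by their fixed schemes. Equations for Schubert varieties can therefore be tested on the torus. For $SL_n$ we deduce that the equations of Finkelberg and Mirković [FM] are correct over $\mathbb Z$. Hence Tanisaki's equations [T] generate the ideals of nilpotent orbit closures in every characteristic. In characteristic 0 these results are due to [KMWY] and [W]; in positive characteristic the Pappas–Rapoport case was treated in [MWY].

In §1 we recall Schubert schemes and show, by Ramanathan's method [R], that they are cut out by sections of $\mathcal L$. The theorem is proved in §2. The annihilation operators are defined there through loops in the dual torus, as in [B] 1.5(iii) and 3.10(b); this is what makes the argument work at all primes. Quiver varieties are the subject of §3, and equations that of §4.

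## §1 Schubert schemes

**1.1** Let $G$ be a split, simply connected, simply laced simple group over $\mathbb Z$, with split maximal torus $T$. Write $G(O)\subset G(F)$ for the groups $R\mapsto G(R[[t]])\subset G(R((t)))$. Let $\Gamma$ be the coroot lattice. We identify it with the root lattice by the form with $(\alpha,\alpha)=2$. The simple roots are $\alpha_i$, and $\omega_i$ is the dual basis of $\Gamma^\vee$.

The dual torus $T^\vee=\Gamma^\vee\otimes\mathbb G_m$ is also the maximal torus of the adjoint group. So $T^\vee(F)$ acts on $G(F)$ by conjugation.

Fix $\varpi\in\Gamma^\vee$, zero or minuscule. Set
$$K=t^{\varpi}G(O)t^{-\varpi},\qquad Gr=G(F)/K,\qquad p_\mu=t^{\mu-\varpi}K\quad(\mu\in\varpi+\Gamma).$$
Over $\mathbb C$ this is the connected component of the Grassmannian of the adjoint group that contains $t^\varpi$, and $p_\mu$ is the point $t^\mu$.

Choose an Iwahori subgroup $I$ with $T(O)\subset I\subset G(O)\cap K$. A *Schubert scheme* is the scheme-theoretic closure of an orbit $Ip_\mu$. For dominant $\lambda$ the closure $X^\lambda$ of $G(O)p_\lambda$ is an example. Schubert schemes are stable under $T^\vee(O)$ and under loop rotations.

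**1.2** We use the following standard facts; see [M], [F], and [Ku] ch. 8.

(a) A Schubert scheme is projective and flat over $\mathbb Z$, and its geometric fibres are irreducible normal varieties. The ind-scheme $Gr$ is the inductive limit of Schubert schemes.

(b) The ample line bundle $\mathcal L$ of level one is equivariant for $T$ and for loop rotations. Let $X\subset X'$ be Schubert schemes and $k$ a field. Then $\mathcal L$ is globally generated on $X_k$, it has no higher cohomology there, and $H^0(X'_k,\mathcal L)\to H^0(X_k,\mathcal L)$ is surjective. Hence $H^0(X,\mathcal L)$ is a free abelian group, its formation commutes with base change, and $H^0(X',\mathcal L)\to H^0(X,\mathcal L)$ is surjective.

(c) The space $D(X):=H^0(X_{\mathbb Q},\mathcal L)^*$ is a Demazure module. The union $L$ of all $D(X)$ is an irreducible integrable module of level one over the affine algebra, so $[ht^m,h't^{-m}]=m(h,h')$ for $h,h'\in\mathfrak t$. The map $Gr_{\mathbb Q}\to\mathbb P(L)$ is equivariant. It sends $p_\mu$ to the line of an extremal vector $v_\mu$, which has $T$-weight $-\mu$ and is killed by $t\,\mathfrak t[[t]]$. By the Frenkel–Kac–Segal theorem [FK],
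$$L=\bigoplus_{\mu\in\varpi+\Gamma}\operatorname{Sym}\big(t^{-1}\mathfrak t[t^{-1}]\big)\otimes v_\mu .\tag{1.2.1}$$

(d) In characteristic $p$, the Bott–Samelson variety of any word in the simple affine reflections has a Frobenius splitting compatible with the subvarieties defined by all subwords.

**1.3 Lemma.** Let $X\subset X'$ be Schubert schemes and $\mathcal I$ the ideal sheaf of $X$ in $X'$. Then $\mathcal I\otimes\mathcal L$ is generated by its global sections.

*Proof.* Consider the cokernel of $H^0(X',\mathcal I\otimes\mathcal L)\otimes\mathcal O\to\mathcal I\otimes\mathcal L$. By 1.2(a),(b) its formation commutes with passage to a fibre over $\mathbb Z$. Its support is proper over $\mathbb Z$. So it is enough to work over an algebraically closed field of characteristic $p$. We use the general properties of splittings from [BK] ch. 1.

For a $K$-stable Schubert variety $X''$ set
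$$Z=\{(gK,ghK):\ gK\in X',\ hK\in X''\}\subset Gr\times Gr .$$
Take $X''$ so large that $Z\supset X'\times X'$. The variety $Z$ is a locally trivial bundle over $X'$ with fibre $X''$, so it is normal. Let $Z_1\subset Z$ be the preimage of $X$, and let $\Delta\simeq X'$ be the diagonal.

Concatenate reduced words for $X'$ and $X''$. The resulting Bott–Samelson variety maps birationally onto $Z$, and both $Z_1$ and $\Delta$ are images of subvarieties defined by subwords. By 1.2(d), $Z$ is split compatibly with $Z_1\cup\Delta$.

For $m\ge1$ the bundle $\mathcal L\boxtimes\mathcal L^m$ is ample on $Z$. Hence its product with the ideal of $Z_1\cup\Delta$ has no $H^1$. Therefore every section of $\mathcal I\otimes\mathcal L^{m+1}$ on $\Delta$ extends to a section of $\mathcal L\boxtimes\mathcal L^m$ on $Z$ that vanishes on $Z_1$. Restricting this extension to $X'\times X'$, we see that the multiplication map
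$$H^0(X',\mathcal I\otimes\mathcal L)\otimes H^0(X',\mathcal L^m)\to H^0(X',\mathcal I\otimes\mathcal L^{m+1})$$
is surjective. For large $m$ the sheaf $\mathcal I\otimes\mathcal L^{m+1}$ is globally generated, and the lemma follows. $\square$

## §2 The spectrum of annihilation operators

**2.1** We first describe $Gr^T$. Its only geometric points are the $p_\mu$, since each $I$-orbit has one fixed point.

Let $G[t^{-1}]_1$ be the kernel of evaluation at $t=\infty$. The map $u\mapsto t^\mu ut^{-\varpi}K$ identifies it with an open neighbourhood of $p_\mu$, on which $T$ acts by conjugation. The centralizer of $T$ in $G$ is $T$. So $Gr^T=\bigsqcup S_\mu$, where the $R$-points of $S_\mu$ are
$$t^{\mu-\varpi}\prod_i f_i(t)^{\alpha_i}\,K,\qquad f_i(t)=1+\sum_{n\ge1}a_{i,n}t^{-n}\in R[t^{-1}]^\times .$$
Invertibility of $f_i$ means that its coefficients $a_{i,n}$ are nilpotent. Thus
$$S_\mu=\varinjlim_N\ \operatorname{Spec}A/A_{>N},\qquad A:=\mathbb Z[a_{i,n}],\quad \deg a_{i,n}=n .$$
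The grading on $A$ comes from loop rotations.

**2.2** Decompose $H^0(X,\mathcal L)$ under $T$ and loop rotations. The summand with given weights does not depend on $X$ once $X$ is large, because the restriction maps are surjections of free groups of bounded rank. Denote these stable summands by $M^\mu_n$. They are indexed so that $M^\mu_n\otimes\mathbb Q$ is dual to the degree $n$ part of the $\mu$-th summand of (1.2.1). Set $M^\mu=\bigoplus_nM^\mu_n$ and $M=\bigoplus_\mu M^\mu$.

Elements of $M$ are sections of $\mathcal L$ on $Gr$, and $M\to H^0(X,\mathcal L)$ is surjective for every $X$. By (1.2.1),
$$\operatorname{rank}M^\mu_n=\operatorname{rank}A_n .\tag{2.2.1}$$

The torus $T$ acts trivially on $S_\mu$, and it acts on $\mathcal L|_{S_\mu}$ by the character $\mu$. Hence $M^\nu$ vanishes on $S_\mu$ for $\nu\ne\mu$. In the same way $M^\mu_n$ vanishes at $p_\mu$ for $n>0$. Since $\mathcal L$ is globally generated, a generator $\sigma_\mu$ of $M^\mu_0\simeq\mathbb Z$ trivializes $\mathcal L$ at $p_\mu$, and so on all of $S_\mu$. Restriction therefore gives a map of graded groups
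$$\rho:M^\mu\to A,\qquad s\mapsto (s/\sigma_\mu)|_{S_\mu}.$$

**2.3** Now we define the annihilation operators over $\mathbb Z$. Let $z$ be the coordinate on $\mathbb A^1$. The element
$$g_i(z)=(1-zt)^{\omega_i}\in T^\vee(\mathbb Z[z][[t]])$$
acts on $X\times\mathbb A^1$, and acts trivially at $z=0$.

The scheme $X$ is normal, so $\operatorname{Pic}(X\times\mathbb A^1)=\operatorname{Pic}X$. Hence $g_i(z)$ lifts to $\mathcal L$. The invertible functions on $X\times\mathbb A^1$ are constant, so there is exactly one lift that is the identity at $z=0$. By uniqueness these lifts are compatible with inclusions of Schubert schemes. Write the resulting operator on $H^0(X,\mathcal L)[z]$ as $1+\sum_{n\ge1}\hat a_{i,n}z^n$.

By uniqueness again, over $\mathbb Q$ this operator is the transpose of
$$g_i(z)^{-1}=\exp\Big(\sum_{n\ge1}\frac{z^n}{n}\,\omega_it^n\Big)\tag{2.3.1}$$
acting on $D(X)$. So the $\hat a_{i,n}$ commute, preserve $T$-weights, and raise the degree by $n$. Letting $a_{i,n}$ act as $\hat a_{i,n}$, we make $M^\mu$ a graded $A$-module.

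**2.4 Proposition.** The map $\rho:M^\mu\to A$ is an isomorphism of $A$-modules.

*Proof.* Both sides are torsion free, so $A$-linearity can be checked over $\mathbb Q$. Take a point of $S_\mu$ with values in a $\mathbb Q$-algebra, and write
$$\prod_i f_i^{\alpha_i}=e^{\psi},\qquad \psi=\sum_{n\ge1}h_nt^{-n}.$$
Then $\log f_i=\sum_n(\omega_i,h_n)t^{-n}$. The image of the point in $\mathbb P(L)$ is the line of $e^\psi v_\mu$. Normalize $v_\mu$ by $\langle\sigma_\mu,v_\mu\rangle=1$. The value of $\rho(s)$ at our point is then $\langle s,e^\psi v_\mu\rangle$.

The vector $v_\mu$ is killed by $\omega_it^n$, and $[\omega_it^n,\psi]=n(\omega_i,h_n)$. So (2.3.1) gives
$$g_i(z)^{-1}e^\psi v_\mu=\exp\Big(\sum_n(\omega_i,h_n)z^n\Big)\,e^\psi v_\mu=\Big(1+\sum_na_{i,n}z^n\Big)\,e^\psi v_\mu .$$
This says that $\rho(\hat a_{i,n}s)=a_{i,n}\rho(s)$.

Since $\rho(\sigma_\mu)=1$, the map $\rho$ is surjective. In each degree it is a surjection of free groups of the same finite rank, by (2.2.1). So it is bijective. $\square$

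**2.5** For a closed subscheme $Y\subset Gr$ of finite type, let $J_Y\subset M$ be the group of sections that vanish on $Y$. We call $Y$ *admissible* if it is stable under $T^\vee(O)$ and loop rotations, and is the scheme of common zeros of $J_Y$.

**Theorem.** (i) If $Y$ is admissible, then restriction gives an isomorphism
$$M/J_Y\xrightarrow{\ \sim\ }H^0(Y^T,\mathcal L).$$

(ii) Two admissible subschemes with the same fixed scheme coincide.

*Proof.* Since $Y$ is stable under $T$ and loop rotations, $J_Y$ is a sum of graded subgroups $J^\mu\subset M^\mu$. It contains all but finitely many $M^\mu_n$, because $Y$ lies in a Schubert scheme.

Let $s\in J_Y$. Then $g_i(z)s$ vanishes on $Y\times\mathbb A^1$, so every coefficient $\hat a_{i,n}s$ lies in $J_Y$. Thus $J^\mu$ is an $A$-submodule. By 2.4, the subgroup $\rho(J^\mu)\subset A$ is already an ideal.

Now $Y\cap S_\mu$ is the scheme of zeros of $J_Y$ on $S_\mu$, and the $J^\nu$ with $\nu\neq\mu$ vanish there. Therefore
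$$Y\cap S_\mu=\operatorname{Spec}A/\rho(J^\mu).\tag{2.5.1}$$
By 2.4 one has $A/\rho(J^\mu)\simeq M^\mu/J^\mu$, which proves (i). Formula (2.5.1) also shows that $Y^T$ determines $J_Y$, and $J_Y$ determines $Y$. This proves (ii). $\square$

**2.6** *Proof of the theorem of the Introduction.* A Schubert scheme $X$ is admissible by 1.3, and $M/J_X=H^0(X,\mathcal L)$. So 2.5(i) gives the assertion over $\mathbb Z$. In particular $H^0(X^T,\mathcal L)$ is free of finite rank, so $X^T$ is finite and flat. Both sides commute with base change: the source by 1.2(b), and the target because $X^T$ is affine and fixed points commute with base change. $\square$

*Remark.* By 2.4 and (2.5.1), the weight $\mu$ part of $H^0(X,\mathcal L)$ is a cyclic $A$-module whose annihilator is the ideal of $X\cap S_\mu$. In the language of [B], the fixed scheme is the scheme-theoretic support of the Demazure module on the spectrum of annihilation operators.

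## §3 The quiver counterpart

**3.1** Let $\lambda\in\varpi+\Gamma$ be dominant and $\mu=\lambda-\sum v_i\alpha_i$. Denote by $\mathfrak M(\lambda,\mu)$ the smooth Nakajima variety for the Dynkin diagram of $G$, with dimension vector $(v_i)$ and framing $w_i=(\lambda,\alpha_i)$. Let $\mathcal V_i$ be its tautological bundles. We need three known results.

(a) The ring $H^*(\mathfrak M(\lambda,\mu),\mathbb Z)$ is torsion free ([N] §7). It is generated by the Chern classes of the $\mathcal V_i$ [MN].

(b) The sum $\bigoplus_\mu H_*(\mathfrak M(\lambda,\mu),\mathbb C)$ is a $\mathfrak g[t]$-module, and the $\mu$-th summand is its weight space of weight $\mu$. For $n\ge1$ the element $\omega_it^n$ acts by cap product with $-n!\operatorname{ch}_n(\mathcal V_i)$. This module is the local Weyl module of highest weight $\lambda$. See [V], [KN]; the substitution $t\mapsto-t$ may be needed to match conventions.

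(c) The local Weyl module of highest weight $\lambda$ is $D(X^\lambda)\otimes\mathbb C$, twisted by the Chevalley involution [FL].

The coefficients of the series $f_i(t)^{-1}$ generate $A$ freely. Define a ring homomorphism $\kappa:A\to H^*(\mathfrak M(\lambda,\mu),\mathbb Z)$ by
$$f_i(t)^{-1}\mapsto\sum_n(-1)^nc_n(\mathcal V_i)\,t^{-n}.$$

**3.2 Theorem.** The map $\kappa$ induces an isomorphism of graded rings
$$\mathcal O(X^\lambda\cap S_\mu)\xrightarrow{\ \sim\ }H^{2*}(\mathfrak M(\lambda,\mu),\mathbb Z).$$

*Proof.* Both rings are torsion free quotients of $A$, by 2.6 and 3.1(a). So it suffices to compare the two ideals in $A\otimes\mathbb C$.

By the Remark in 2.6, the first ideal is the annihilator of the weight $-\mu$ part of $D(X^\lambda)\otimes\mathbb C$, where $f_i(z^{-1})$ acts by (2.3.1). By 3.1(b),(c) this weight space is $H_*(\mathfrak M(\lambda,\mu),\mathbb C)$. The Chevalley involution changes the sign of $\omega_it^n$, so this element now acts by the $n$-th power sum of the Chern roots $x$ of $\mathcal V_i$. Hence $f_i(z^{-1})$ acts by $\prod_x(1-zx)^{-1}$, which means that $A$ acts through $\kappa$. Homology is a faithful module over cohomology, so the annihilator is the kernel of $\kappa$. $\square$

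**3.3** Suppose $\mu$ is dominant, and work over $\mathbb C$. The slice $X^\lambda\cap G[t^{-1}]_1p_\mu$ is the Coulomb branch of the same quiver gauge theory [BFN]. Its only fixed point is $p_\mu$, and it contains $X^\lambda\cap S_\mu$. So its fixed scheme is $X^\lambda\cap S_\mu$. By the argument of 2.1, a regular cocharacter of $T$ has the same fixed scheme. Thus 3.2 contains Hikita's conjecture for every ADE quiver and every framing.

## §4 Equations

**4.1** Let $G=SL_n$, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$ be a partition of $N$ with column lengths $\lambda'_j$. For suitable $\varpi$, the ind-scheme $Gr$ parametrizes the lattices $gR[[t]]^n$ with $\det g\in t^NR[[t]]^\times$. Set
$$d_r=\lambda_{n-r+1}+\dots+\lambda_n=\sum_j\max(0,\lambda'_j-n+r).$$
Let $Y^\lambda\subset Gr$ be the subscheme on which all $r\times r$ minors of $g$ are divisible by $t^{d_r}$, for every $r$. It is of finite type and contains $X^\lambda$.

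**Theorem.** One has $Y^\lambda=X^\lambda$ as schemes over $\mathbb Z$.

By 2.5(ii) it is enough to show that $Y^\lambda$ is admissible and has the right fixed scheme.

**4.2 Lemma.** The subscheme $Y^\lambda$ is admissible.

*Proof.* Stability under $T^\vee(O)$ and loop rotations is clear. We must show that $Y^\lambda$ is cut out by elements of $M$. Its equations say, equivalently, that the $r\times r$ minors of $g^{-1}$ are divisible by $t^{d_{n-r}-N}$.

Let $w_g$ be the Plücker line of our lattice in the semi-infinite wedge space. The Plücker coordinates are elements of $M$. For the standard basis $e_a$ set $\psi_a(z)=\sum_me_at^mz^{-m-1}$, and consider
$$\psi_{a_1}(z)\wedge\dots\wedge\psi_{a_r}(z)\wedge w_g .\tag{4.2.1}$$
Each coordinate of each coefficient of this series is a finite linear combination of Plücker coordinates.

Exterior multiplication by $w_g$ embeds $\Lambda^r\big(R((t))^n/gR[[t]]^n\big)\otimes w_g$ into the wedge space. Apply $g^{-1}$ to the quotient. The class of $\psi_a(z)$ becomes
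$$\sum_b\big(g^{-1}(z)\big)_{ba}\,\xi_b(z),\qquad \xi_b(z)=\sum_{m\ge0}e_bt^{-m-1}z^m .$$
So (4.2.1) becomes a combination of the series $\xi_{b_1}(z)\wedge\dots\wedge\xi_{b_r}(z)$, $b_1<\dots<b_r$. Its coefficients are the minors of $g^{-1}(z)$ with columns $a_1,\dots,a_r$. The constant terms of those series are part of a basis. Hence (4.2.1) is divisible by a given power of $z$ if and only if all these minors are. $\square$

**4.3** Let $B(\lambda,\mu)$ be the ring of functions on $Y^\lambda\cap S_\mu$. It is generated by the coefficients of monic polynomials $g_1,\dots,g_n$ of degrees $\mu_1,\dots,\mu_n$, where $\sum\mu_a=N$. The relations say that
$$t^{d_r}\ \text{ divides }\ \prod_{a\in P}g_a\qquad\text{for all } P\subset\{1,\dots,n\},\ |P|=r .$$
Let $m(\lambda,\mu)$ be the number of matrices with entries $0,1$ whose row sums are $\mu_a$ and whose column sums are $\lambda'_j$. The next lemma is an integral form of the inductions of Tanisaki [T] and Brundan–Ostrik [BO].

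**Lemma.** As an abelian group, $B=B(\lambda,\mu)$ is spanned by at most $m(\lambda,\mu)$ elements.

*Proof.* We use induction on $n$; the case $n=1$ is clear.

(a) Write $g_n=\sum_{j=0}^q\phi_jt^j$, where $q=\mu_n$ and $\phi_q=1$. The other $\phi_j$ are nilpotent. Write a monomial in them as $u=\phi_{j_0}\phi_{j_1}\cdots$, where $j_0\le j_1\le\cdots$ and $j_i=q$ for large $i$. Order the monomials by the lexicographic order of these sequences.

Let $B_{\le u}$ and $B_{<u}$ be the ideals generated by the monomials $\le u$ and $<u$. They form a finite filtration of $B$. The quotient $Q_u=B_{\le u}/B_{<u}$ is generated by $u$ and is killed by $\phi_0,\dots,\phi_{q-1}$.

Let $C$ be the complement of $\{j_i+i+1: i\ge0\}$ in the positive integers. The map $u\mapsto C$ is a bijection between monomials and sets of $q$ positive integers.

(b) Suppose that $\gamma=\sum\gamma_it^i\in B[t]$ and that $t^l$ divides $g_n\gamma$. We claim that if $j_i+i<l$, then $\phi_{j_0}\cdots\phi_{j_i}\gamma_i$ is a $B$-linear combination of products $\phi_{j'_0}\cdots\phi_{j'_i}$ whose sorted index sequence is lexicographically smaller than $(j_0,\dots,j_i)$.

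Argue by induction on $i$. The coefficient of $t^{j_i+i}$ in $g_n\gamma$ vanishes, so
$$\phi_{j_i}\gamma_i=-\sum_{j<j_i}\phi_j\gamma_{i+j_i-j}-\sum_{j>j_i}\phi_j\gamma_{i+j_i-j}.$$
Multiply by $\phi_{j_0}\cdots\phi_{j_{i-1}}$. The terms of the first sum then have the required form. A term of the second sum contains $\gamma_{i'}$ with $i'<i$, and we apply the induction hypothesis to its first $i'+1$ factors. Further factors can only lower the initial entries of a sorted sequence, so the claim follows.

For the same reason, $u\gamma_i\in B_{<u}$ whenever $j_i+i<l$. This inequality holds exactly for $i<l-|C\cap[1,l]|$.

(c) Take $P\subset\{1,\dots,n-1\}$ with $|P|=r$, and set $l=\lambda_{n-r}=d_{r+1}-d_r$. Write $\prod_{a\in P}g_a=t^{d_r}\gamma$. Then $t^l$ divides $g_n\gamma$. By (b), modulo the annihilator of $Q_u$ the product $\prod_{a\in P}g_a$ is divisible by $t^{\bar d_r}$, where
$$\bar d_r=d_{r+1}-|C\cap[1,\lambda_{n-r}]| .$$

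The cases $r=0$ and $r=n-1$ show that $Q_u=0$ unless $[1,\lambda_n]\subset C\subset[1,\lambda_1]$. For such $C$, remove one box from each column $j\in C$ of $\lambda$ and reorder the columns. We get a partition $\bar\lambda$ with at most $n-1$ rows, and the $\bar d_r$ are the numbers attached to $\bar\lambda$ in 4.1.

So $Q_u$ is a cyclic module over $B(\bar\lambda,\bar\mu)$, where $\bar\mu=(\mu_1,\dots,\mu_{n-1})$. By induction it is spanned by at most $m(\bar\lambda,\bar\mu)$ elements. Sorting matrices by their last row $C$ shows that these numbers add up to $m(\lambda,\mu)$. $\square$

**4.4** *Proof of Theorem 4.1.* As a $\mathfrak g$-module, $H^0(X^\lambda_{\mathbb C},\mathcal L)$ is $\bigotimes_j\Lambda^{\lambda'_j}\mathbb C^n$ [FL]. By 2.6 the ring $\mathcal O(X^\lambda\cap S_\mu)$ is therefore free of rank $m(\lambda,\mu)$. It is a quotient of $B(\lambda,\mu)$, so by 4.3 the two rings coincide. Now apply 4.2 and 2.5(ii). $\square$

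**Corollary.** Let $k$ be any field and $\lambda$ a partition of $n$. Consider the closure of the class of nilpotent $n\times n$ matrices $x$ of Jordan type $\lambda$. Its ideal is generated by the coefficients of $t^s$, $s<d_r$, in the $r\times r$ minors of $t-x$, for $1\le r\le n$.

*Proof.* We use Lusztig's embedding [Lu]. The map $x\mapsto(t-x)R[[t]]^n$ identifies the scheme defined by these equations with an open subscheme of $Y^\lambda_k$. Its image consists of the lattices for which the constant vectors $e_a$ form a basis of the quotient of $R[[t]]^n$ by the lattice. By 4.1 and 1.2(a) this scheme is reduced. Its points are the nilpotent matrices of Jordan type $\le\lambda$. $\square$

**4.5** (independent of the above). For any simple $G$ over $\mathbb C$, [FM] defines $Y^\lambda$ by requiring that in each irreducible representation the pole of $g$ be no worse than that of $t^\lambda$. The reducedness conjecture of [KWWY] says that $Y^\lambda=X^\lambda$. Counterexamples in type $E$ were found in [BHY]. A test on the torus shows that the failure is more general.

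**Proposition.** If $G$ is not of type $A$ or $C$, then $Y^\lambda\ne X^\lambda$ for some $\lambda$.

*Proof.* Choose $\lambda$ as follows, in Bourbaki's notation:

- $(2,1,1,0,\dots,0)$ for $B_n$ with $n\ge3$ and for $D_n$ with $n\ge4$;
- the highest coroot for $G_2$, $F_4$ and $E_8$;
- $\omega_1+\omega_6$ for $E_6$, and $2\omega_7$ for $E_7$.

In each case $\lambda=-w_0\lambda$, and its coefficients in the basis of simple coroots are integers $\ge2$. Also $\lambda\not\ge2\vartheta$, where $\vartheta$ is the dominant short coroot.

Take $h\in\mathfrak t$ with $(h,h)\ne0$. The point $\exp(\epsilon h/t)$ over $\mathbb C[\epsilon]/\epsilon^3$ has a pole of order at most 2 in every representation, so it lies in $Y^\lambda$.

Let $x_1\in\mathfrak g$ be the coefficient of $t^{-1}$ on $G[t^{-1}]_1$. By [AH] Theorem 1.1, the condition $\lambda\not\ge2\vartheta$ implies that $x_1$ is nilpotent at every point of $X^\lambda\cap G[t^{-1}]_1$. So $(x_1,x_1)$ vanishes on this reduced scheme. At our point it equals $\epsilon^2(h,h)\neq0$. $\square$

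I do not know whether $Y^\lambda=X^\lambda$ in type $C$.
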